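\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
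\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title[A dense orbit that is bounded in every direction]{A dense diagonal orbit on $\SL_4(\RR)/\SL_4(\ZZ)$ that is bounded in every direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a unimodular lattice in $\RR^4$ that has a dense orbit under a two-dimensional diagonal group, and a bounded orbit under each one-parameter subgroup of that group. For all $m,n\ge2$ we also construct real $m\times n$ matrices with algebraically independent entries that are badly approximable for a continuum of weights.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main results}
Let $X_n=\SL_n(\RR)/\SL_n(\ZZ)$ be the space of unimodular lattices in $\RR^n$. For a subgroup $F$ of $\SL_n(\RR)$, put
\begin{equation*}
E(F):=\{\Lambda\in X_n: F\Lambda\text{ is bounded in }X_n\}.
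\end{equation*}
When $F$ is a diagonalizable one-parameter subgroup, the size of this set is now well understood. Kleinbock and Margulis \cite{KM} showed that it has full Hausdorff dimension. An, Guan and Kleinbock \cite{AGK} proved that it is hyperplane absolute winning for $n=3$, and conjectured the same on every homogeneous space of finite volume. Guan and Wu \cite{GW} confirmed this for a class of flows on each $X_n$, and C.~Wu \cite{Wu2} recently proved the whole conjecture. In particular, any countable family of such flows has many common bounded points.

Games do not apply to uncountable families. The basic family of this kind consists of all one-parameter subgroups of a connected diagonal group $D$ with $\dim D\ge2$. It is closely tied to rigidity: for the full positive diagonal group $A_n$, $n\ge3$, a conjecture of Cassels and Swinnerton-Dyer \cite{CS} and Margulis \cite{Mar} asserts that all bounded orbits are compact, and Einsiedler, Katok and Lindenstrauss \cite{EKL} proved that $E(A_n)$ has dimension only $n-1$. Of course $E(D)\subset E(F)$ whenever $F\subset D$. So the link between the two subjects is the following question of uniform boundedness.

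\begin{question}\label{question}
Suppose that $F\Lambda$ is bounded for every one-parameter subgroup $F$ of $D$. Must $D\Lambda$ be bounded?
\end{question}

By Baire's theorem, the hypothesis implies that the orbit of $\Lambda$ under some open cone of $D$ is bounded, and such cones fill a dense open set of directions. Our main theorem says that the full orbit may nevertheless be dense. From now on, let
\begin{equation*}
D:=\{d(t_1,t_2):t_1,t_2\in\RR\},\qquad d(t_1,t_2):=\diag(e^{t_1},e^{t_2},e^{-t_1},e^{-t_2}).
\end{equation*}

\begin{theorem}\label{main1}
There are a lattice $\Lambda\in X_4$ and a compact set $K\subset X_4$ with the following properties.
\begin{enumerate}
\item For every nontrivial one-parameter subgroup $F=\{f_t\}$ of $D$, we have $f_t\Lambda\in K$ once $|t|$ is large enough. In particular, $\Lambda\in E(F)$.
\item The orbit $D\Lambda$ is dense in $X_4$.
\end{enumerate}
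\end{theorem}

\begin{corollary}\label{cor}
For every $n\ge4$, Question \ref{question} has a negative answer for some connected subgroup of $A_n$ of dimension $\max\{2,n-3\}$.
\end{corollary}

Irregular orbits of higher rank diagonal groups on $X_n$ were found by Maucourant \cite{Mau} and Shapira \cite{Sh}. The closest work to ours is that of Wang and Wei \cite{WW}. They obtained bounded orbits with inhomogeneous closures for the same group $D$, among others, by mixing the coordinates of a direct sum of lattices with bounded orbits. Reducible lattices are the source of boundedness here too. However, in their examples finitely many rational splittings control the whole orbit, while we use an infinite sequence of splittings, each valid only on a bounded part of $D$.

\subsection{Connection to number theory}
A \emph{weight} is a vector with nonnegative coordinates that sum to $1$. Given weights $\br\in\RR^m$, $\bs\in\RR^n$ and a real $m\times n$ matrix $Y$, write
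\begin{equation*}
g_t^{\br,\bs}:=\diag(e^{r_1t},\ldots,e^{r_mt},e^{-s_1t},\ldots,e^{-s_nt}),\qquad
u_Y:=\begin{pmatrix}I_m&Y\\0&I_n\end{pmatrix}.
\end{equation*}
Let $\Bad(\br,\bs)$ be the set of $Y$ for which $\{g_t^{\br,\bs}u_Y\ZZ^{m+n}:t\ge0\}$ is bounded. By the correspondence of Dani \cite{Da} and Kleinbock \cite{Kl}, for positive weights these are the $(\br,\bs)$-badly approximable matrices.

A pair of real numbers violates Littlewood's conjecture exactly when it is badly approximable for all weights with one common constant (see \cite{EKL}). This led Schmidt \cite{S2} to ask about two weights, a problem solved by Badziahin, Pollington and Velani \cite{BPV}. After the work of An \cite{An}, Guan and Yu \cite{GY}, Beresnevich, Nesharim and Yang \cite{BNY} and C.~Wu \cite{Wu1}, each $\Bad(\br,\bs)$ is known to be winning, which settles the problem for countably many weights. The next theorem treats a closed segment of weights. It shows that being badly approximable for each weight in the segment does not provide a common constant.

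\begin{theorem}\label{main2}
There is a real $2\times2$ matrix $Y$ that lies in $\Bad(\br,\br)$ for every weight $\br\in\RR^2$, and for which the union of the corresponding trajectories, namely $\{d(t_1,t_2)u_Y\ZZ^4:t_1,t_2\ge0\}$, is dense in $X_4$.
\end{theorem}

Two entries of our matrix $Y$ are equal. If one leaves out the weights at which blocks collide, a simpler form of the construction works in all sizes and avoids every algebraic relation. Let $k\ge2$. For $1\le i\le k$, let $\br^i\in\RR^{m_i}$ and $\bs^i\in\RR^{n_i}$ be weights with positive coordinates, and put $m=\sum m_i$, $n=\sum n_i$. A weight $\lambda\in\RR^k$ defines weights
\begin{equation*}
\br(\lambda):=(\lambda_1\br^1,\ldots,\lambda_k\br^k),\qquad \bs(\lambda):=(\lambda_1\bs^1,\ldots,\lambda_k\bs^k).
\end{equation*}
We call $\lambda$ \emph{separated} if, both in $\br(\lambda)$ and in $\bs(\lambda)$, every coordinate of a block is larger than every coordinate of the next block. Separated weights form a nonempty relatively open subset of the $(k-1)$-simplex.

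\begin{theorem}\label{main3}
The real $m\times n$ matrices that belong to
\begin{equation*}
\bigcap_{\lambda\text{ separated}}\Bad\big(\br(\lambda),\bs(\lambda)\big)
\end{equation*}
and whose entries are algebraically independent over $\QQ$ form a set of Hausdorff dimension at least $m_1n_1$.
\end{theorem}

For instance, for any $m,n\ge2$ the theorem gives dimension at least $(m-1)(n-1)$ for the family of all weights with
$$r_1=\cdots=r_{m-1}>r_m,\qquad s_1=\cdots=s_{n-1}>s_n,\qquad r_m=s_n.$$
These have the shape studied in \cite{GY,GW}. Suitable block triangular matrices lie in the intersection for an obvious reason (see the proof of Lemma \ref{state}), so the content of the theorem is the algebraic independence.

\begin{remark}
Our method needs at least two expanding and two contracting coordinates, and it needs proper subspaces whose volume is preserved by the acting group. It therefore does not decide Question \ref{question} for the full group $A_n$, nor the corresponding question for vectors. It does not bear on the truth of Littlewood's conjecture.
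\end{remark}

\subsection{Structure of the paper}
The lattice of Theorem \ref{main1} is built from three badly approximable numbers $\alpha,\beta,\gamma$. We arrange that $\gamma$ and $\beta$ are, in turn, extremely close to elements of $\ZZ\alpha+\ZZ$. Each such near relation keeps the orbit bounded on a large polygon in $D$, and consecutive polygons overlap. The idea of interlacing two sequences of degenerate approximants goes back to Khintchine's construction of singular vectors \cite{Kh}; see also \cite{Da}. The polygons leave thin gaps near one direction, and there we steer the orbit through prescribed open sets.

Section \ref{sec-good} prepares a supply of intervals, in the manner of Schmidt \cite{S1}. In Section \ref{sec-dio} we state Theorem \ref{main4}, from which Theorems \ref{main1} and \ref{main2} follow, and prove a criterion for boundedness. The steering is done in Section \ref{sec-visit}, which is the main step. Theorem \ref{main4} is proved in Section \ref{sec-proof}. The last section contains the proofs of the results stated above.

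For a lattice $\Lambda$, we denote by $\delta(\Lambda)$ the least supremum norm of a nonzero vector of $\Lambda$. By Mahler's criterion, a subset of $X_n$ is bounded if and only if $\delta$ is bounded away from zero on it. Matrices carry the operator norm associated with the supremum norm. We write $\langle x\rangle$ for the distance from $x\in\RR$ to $\ZZ$.

\section{Good intervals}\label{sec-good}

Fix the constants
\begin{equation*}
R=100,\qquad \theta=\frac1{2R},\qquad c=\frac1{8R^2},
\end{equation*}
and let
\begin{equation*}
\cB:=\{x\in\RR: q\langle qx\rangle\ge c\text{ for all }q\in\NN\},
\end{equation*}
where $\NN=\{1,2,\ldots\}$. Intervals in this section are compact and have positive length. We call an interval $I$ \emph{good} if
\begin{equation*}
q\langle qx\rangle>c\quad\text{for all }x\in I\text{ and all }q\in\NN\text{ with }q^2|I|\le\theta.
\end{equation*}
For a finite set $\cN\subset\NN$, we call $I$ \emph{$\cN$-good} if $nI$ is good for each $n\in\cN$.

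The interval $[0,1]$ is $\cN$-good for every $\cN$, and integer translates of an $\cN$-good interval are $\cN$-good. The property also survives a small change of the endpoints. Indeed, such a change brings in no new denominator $q$, and there are only finitely many strict inequalities to preserve.

\begin{lemma}\label{divide}
If an $\cN$-good interval is divided into $R$ equal parts, then at most $2\#\cN$ of the parts fail to be $\cN$-good.
\end{lemma}

\begin{proof}
It is enough to consider $\cN=\{1\}$. Let $I$ be good, of length $\lambda$. A part that is not good contains a point within $c/q^2$ of a fraction $p/q$ with $\theta<q^2\lambda\le R\theta=1/2$. Here $c/q^2<\lambda/(4R)$. Two such fractions with different values are at least $2\lambda$ apart, so at most one value lies within $\lambda/(4R)$ of $I$. Its $\lambda/(4R)$-neighborhood meets at most two parts.
\end{proof}

We shall only use sets with $\#\cN\le4$. Thus an $\cN$-good interval $I$ contains at least $(R-2\#\cN)^\ell$ non-overlapping $\cN$-good intervals of length $R^{-\ell}|I|$, for every $\ell\ge0$. By an \emph{$\cN$-limit point} of $I$ we mean the common point of a nested sequence of $\cN$-good subintervals of $I$ whose lengths tend to zero. Every $\cN$-good interval has such a point $x$, and then $nx\in\cB$ for all $n\in\cN$.

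The next lemma lets us tie one variable to another with no loss in the constant $c$.

\begin{lemma}\label{tie}
Let $a\in\NN$, and let $I$ and $J$ be $\{1,a\}$-good. Then there are arbitrarily large $a'\in\NN$ for which one can find $b'\in\ZZ$ and a $\{1,a,a',aa'\}$-good interval $I'\subset I$ with $a'I'+b'\subset J$.
\end{lemma}

\begin{proof}
By shrinking $J$ slightly, we find an interval $[y,y+\lambda]$ and a number $0<\eta<\lambda/4$ with the following property: every interval whose endpoints are within $2\eta$ of $y$ and $y+\lambda$ respectively is $\{1,a\}$-good and lies in $J$.

Let $I_j=[x_j,x_j+\lambda_j]$ be nested $\{1,a\}$-good subintervals of $I$ that shrink to a point $x$. Since $x\in\cB$ is irrational, there is $N$ such that any $N$ consecutive multiples of $x$ come within distance less than $\eta$ of every point of $\RR/\ZZ$. Write $x=x_j+\rho_j\lambda_j$ with $0\le\rho_j\le1$. For large $j$, the inequality $|a'\lambda_j-\lambda|<\eta$ holds for at least $N$ consecutive integers $a'$. For one of these and a suitable $b'\in\ZZ$, we have
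$$|a'x+b'-y-\rho_j\lambda|<\eta.$$
The endpoints of $a'I_j+b'$ are $a'x+b'-\rho_ja'\lambda_j$ and $a'x+b'+(1-\rho_j)a'\lambda_j$. They are within $2\eta$ of $y$ and $y+\lambda$. Hence $a'I_j+b'$ is a $\{1,a\}$-good subinterval of $J$, and we may take $I'=I_j$. Finally, $a'>(\lambda-\eta)/\lambda_j\to\infty$ as $j\to\infty$.
\end{proof}

\section{Converting to the Diophantine setting}\label{sec-dio}

For real numbers $\alpha,\beta,\gamma$, set
\begin{equation*}
Y(\alpha,\beta,\gamma):=\begin{pmatrix}\alpha&\beta\\ \alpha+\gamma&\beta\end{pmatrix},\qquad
\Lambda(\alpha,\beta,\gamma):=u_{Y(\alpha,\beta,\gamma)}\ZZ^4 .
\end{equation*}
This lattice consists of the vectors $(L_1,L_2,q_1,q_2)$, where $p_1,p_2,q_1,q_2\in\ZZ$ and
\begin{equation}\label{forms}
L_1=\alpha q_1+\beta q_2+p_1,\qquad L_2=(\alpha+\gamma)q_1+\beta q_2+p_2.
\end{equation}
Put $\epsilon=10^{-3}$, so that $4\epsilon^2<c$.

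\begin{theorem}\label{main4}
There are $\alpha,\beta,\gamma\in\RR$ such that $\Lambda_0=\Lambda(\alpha,\beta,\gamma)$ has the following properties.
\begin{enumerate}
\item For every $r\in[0,1]$, we have $\delta\big(d(rt,(1-r)t)\Lambda_0\big)>\epsilon$ for all sufficiently large $t$.
\item For every $T>0$, the set $\{d(t_1,t_2)\Lambda_0:t_1,t_2\ge T\}$ is dense in $X_4$.
\end{enumerate}
\end{theorem}

Property (1) will come from the following criterion, which only involves approximation to single real numbers.

\begin{lemma}\label{criterion}
Let $\alpha,\beta,\gamma\in\cB$ and $t_1,t_2\ge0$. Then $\delta\big(d(t_1,t_2)\Lambda(\alpha,\beta,\gamma)\big)>\epsilon$ in each of the following situations.
\begin{enumerate}
\item $t_1\le t_2$.
\item There are $a\in\NN$, $b\in\ZZ$ and $T\ge t_1$ such that $\log a\le t_1-t_2$ and
\begin{equation}\label{relation}
|\xi-a\alpha-b|\le e^{-2T},\qquad q\langle qa\xi'\rangle\ge c\quad\text{for all integers }1\le q\le e^T,
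\end{equation}
where $(\xi,\xi')$ is one of the pairs $(\gamma,\beta)$, $(\beta,\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the integers in \eqref{forms} satisfy
$$|L_i|\le\epsilon e^{-t_i},\qquad |q_i|\le\epsilon e^{t_i}\qquad(i=1,2).$$
It suffices to show that $q_1=q_2=0$, because then $|p_i|=|L_i|<1$. We will use the form
$$L_0:=L_2-L_1=\gamma q_1+p_2-p_1.$$

\textbf{Case $t_1\le t_2$.} We have $|q_1L_0|\le2\epsilon^2<c$. As $\gamma\in\cB$, this forces $q_1=0$. Now $L_2=\beta q_2+p_2$ and $|q_2L_2|<c$, so $q_2=0$.

In situation (2), put $\eta=\xi-a\alpha-b$. Since $t_2\le t_1\le T$, we have
$$|\eta|\le e^{-t_1-t_2},\qquad |L_0|\le2\epsilon e^{-t_2},\qquad |q_2|\le e^T.$$

\textbf{Case $\xi=\gamma$.} The number $L_0-aL_1-\eta q_1$ is congruent to $-a\beta q_2$ modulo $1$, and its absolute value is at most $4\epsilon e^{-t_2}$. Thus $|q_2|\langle q_2a\beta\rangle\le4\epsilon^2<c$, and \eqref{relation} gives $q_2=0$. Then $L_1=\alpha q_1+p_1$ and $|q_1L_1|<c$, so $q_1=0$.

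\textbf{Case $\xi=\beta$.} The number $L_1-\eta q_2$ is congruent to $\alpha(q_1+aq_2)$ modulo $1$, and its absolute value is at most $2\epsilon e^{-t_1}$. Moreover $|q_1+aq_2|\le2\epsilon e^{t_1}$. Since $\alpha\in\cB$, we get $q_1=-aq_2$. Hence $L_0\equiv-a\gamma q_2$ modulo $1$. As $|q_2L_0|\le2\epsilon^2<c$, \eqref{relation} gives $q_2=0$, and then $q_1=0$.
\end{proof}

\section{Visiting an open set}\label{sec-visit}

In this section we show that the orbit can be sent into a given open set without leaving the class of good intervals, and while $\gamma$ stays tied to $\alpha$.

\begin{proposition}\label{visit}
For every nonempty open set $\Omega\subset X_4$ there is $a(\Omega)\in\NN$ with the following property. Let $a\ge a(\Omega)$ and $b$ be integers, let $I,J$ be $\{1,a\}$-good, and let $T>0$. Then there are $\{1,a\}$-good intervals $I'\subset I$, $J'\subset J$ and numbers $t_1,t_2\ge T$ such that
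$$d(t_1,t_2)\Lambda(\alpha,\beta,\gamma)\in\Omega\quad\text{for all }(\alpha,\beta,\gamma)\in I'\times J'\times(aI'+b).$$
\end{proposition}

On the ray $t_1=t_2$, our lattice is an extension of one planar lattice by another. We will see that the extension class is close to an $a$-torsion point of a four-dimensional torus, and that the available torsion points become equidistributed as $a\to\infty$. Moving away from the ray then spreads this torus over $X_4$.

\subsection{Counting congruent matrices}
Write $g_t=\diag(e^t,e^{-t})$ and $u_x=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. For $x\in\cB$ and $t\ge0$ we have $\delta(g_tu_x\ZZ^2)\ge\sqrt c$. So there is a compact set $\cK\subset\SL_2(\RR)$ such that, for all these $x$ and $t$, we can fix a decomposition
\begin{equation}\label{reduce}
g_tu_x=h_t(x)M_t(x),\qquad h_t(x)\in\cK,\quad M_t(x)\in\SL_2(\ZZ).
\end{equation}

\begin{lemma}\label{pairs}
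Let $a\in\NN$ and $1\le W\le\min\{e^t,Ra^{3/2}\}$. Let $S\subset\cB$ be a nonempty set such that
$$e^{-2t}\le|x-x'|\le W^2e^{-2t}\quad\text{for all distinct }x,x'\in S.$$
Then, with an absolute implied constant,
$$\#\{(x,x')\in S^2:M_t(x)\equiv M_t(x')\bmod a\}\ll a^{3.03}.$$
\end{lemma}

\begin{proof}
Fix $x_0\in S$, put $\tau=\log W$, and let $N_x=M_t(x)M_{t-\tau}(x_0)^{-1}$. By \eqref{reduce},
$$N_x=h_t(x)^{-1}g_\tau u_y\,h_{t-\tau}(x_0),\qquad y=e^{2(t-\tau)}(x-x_0)\in[-1,1].$$
Hence $\|N_x\|\asymp W$. If $N_x=N_{x'}$, then $u_{e^{2t}(x'-x)}=h_t(x')h_t(x)^{-1}$ lies in a fixed compact set. So the fibers of the map $x\mapsto N_x$ have bounded size.

Let $\Gamma(a)\subset\SL_2(\ZZ)$ be the principal congruence subgroup of level $a$. Each pair to be counted satisfies $N_{x'}=CN_x$ for some $C\in\Gamma(a)$ with $\|C\|\ll W^2$. We claim that a given $C$ arises from $O(W^2/\|C\|)$ pairs. Both columns of $N_x$ are primitive vectors $v$ with $\|v\|\ll W$ and $\|Cv\|\ll W$. These inequalities define a symmetric convex set of area $O(W^2/\|C\|)$. Such a set contains $O(W^2/\|C\|)$ primitive vectors: either its integer points span $\RR^2$, and their number is at most a constant times the area, or at most two of them are primitive. One column of $N_x$ has norm $\gg W$. It determines the other column modulo its own integer multiples, and so up to $O(1)$ choices. This proves the claim.

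Next we use an elementary count in the style of Sarnak and Xue \cite{SX}: for $Z\ge1$,
\begin{equation}\label{sx}
\#\{C\in\Gamma(a):\|C\|\le Z\}\ll Z^{0.01}\Big(\frac Za+1\Big)\Big(\frac Z{a^2}+1\Big).
\end{equation}
To see this, write $C=I_2+aC'$ and expand $\det C=1$. This gives $\tr\, C\equiv2\bmod a^2$. So there are $O((Z/a+1)(Z/a^2+1))$ choices for the diagonal entries $C_{11},C_{22}$. If $C_{11}C_{22}\ne1$, the divisor bound leaves $O(Z^{0.01})$ choices for the other two entries. If $C_{11}C_{22}=1$, then $C_{11}=C_{22}=\pm1$, one of the other entries vanishes, and the last one is a multiple of $a$. This proves \eqref{sx}.

Summing over the powers of two $Z$ with $1\le Z\ll W^2\ll a^3$, we bound the number of pairs by a constant times
$$\sum_Z\frac{W^2}{Z}Z^{0.01}\Big(\frac Za+1\Big)\Big(\frac Z{a^2}+1\Big)\ll W^2\sum_ZZ^{0.01}\Big(\frac Z{a^3}+1\Big)\ll a^{3.03}.$$
The lemma follows.
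\end{proof}

\subsection{The extension class}
Let $\TT=M_2(\RR)/M_2(\ZZ)$. Let $P\in\SL_4(\ZZ)$ be the map $(x_1,x_2,x_3,x_4)\mapsto(x_1,x_4,x_2,x_3)$, and let $k_s$ be the elementary $4\times4$ unipotent matrix whose $(2,1)$ entry is $e^{-2s}$. Define a continuous map $\Phi_s:\SL_2(\RR)^2\times\TT\to X_4$ by
$$\Phi_s(h_1,h_2,\Theta):=k_sP^{-1}d(s,s)\begin{pmatrix}h_1&0\\0&h_2\end{pmatrix}u_\Theta\ZZ^4.$$

\begin{lemma}\label{class}
Let $a\in\NN$, $b\in\ZZ$ and $t\ge0$. Suppose that $\beta$ and $\gamma=a\alpha+b$ lie in $\cB$. Consider the integer column and row vectors
$$v(\beta):=M_t(\beta)\begin{pmatrix}1\\0\end{pmatrix},\qquad w(\gamma):=-(1,b)M_t(\gamma)^{-1}.$$
Then there is $\Theta=a^{-1}v(\beta)w(\gamma)+O(1/a)$, with an absolute implied constant, such that for all $s\in\RR$,
$$d(t+s,t-s)\Lambda(\alpha,\beta,\gamma)=\Phi_s\big(h_t(\beta),h_t(\gamma),\Theta\big).$$
\end{lemma}

\begin{proof}
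Put $Y_0=\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&0\end{smallmatrix}\right)$ and $V=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. We have $\Lambda(\alpha,\beta,\gamma)=k_0u_{Y_0}\ZZ^4$ and $d(t+s,t-s)k_0=k_sd(t+s,t-s)$. Moreover,
$$Pd(t+s,t-s)P^{-1}=d(s,s)\begin{pmatrix}g_t&0\\0&g_t\end{pmatrix},\qquad
Pu_{Y_0}P^{-1}=\begin{pmatrix}u_\beta&0\\0&u_\gamma\end{pmatrix}u_{\alpha V}.$$
Insert \eqref{reduce}, and move the integer matrix $\diag(M_t(\beta),M_t(\gamma))$ to the right. This gives the required identity with
$$\Theta=\alpha M_t(\beta)VM_t(\gamma)^{-1}=v(\beta)\,(0,\alpha)M_t(\gamma)^{-1}.$$
Since $a(0,\alpha)=(1,\gamma)-(1,b)$, we get
$$a\Theta-v(\beta)w(\gamma)=v(\beta)\,(1,\gamma)M_t(\gamma)^{-1}.$$
By \eqref{reduce}, $v(\beta)=e^th_t(\beta)^{-1}\left(\begin{smallmatrix}1\\0\end{smallmatrix}\right)$ and $(1,\gamma)M_t(\gamma)^{-1}=e^{-t}(1,0)h_t(\gamma)$. Their product is bounded.
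\end{proof}

\subsection{Proof of Proposition \ref{visit}}
We use the equidistribution of expanding horospheres, a standard consequence of mixing (see \cite[Section 2]{KM}): as $s\to+\infty$, the image of the Haar measure of $\TT$ under $\Theta\mapsto d(s,s)u_\Theta\ZZ^4$ converges weakly to the invariant probability measure on $X_4$.

\textbf{Step 1. Choices that depend only on $\Omega$.} The matrix $d(s,s)$ commutes with $\diag(h_1,h_2)$, and $k_s\to I_4$ as $s\to+\infty$. So equidistribution shows that for each $(h_1,h_2)\in\cK^2$ there are $s\ge0$ and $\Theta\in\TT$ with $\Phi_s(h_1,h_2,\Theta)\in\Omega$. By continuity and compactness, there are finitely many open sets $O_i$ covering $\cK^2$, numbers $s_i\ge0$, points $\Theta_i\in\TT$ and a radius $\rho>0$ such that
\begin{equation}\label{cover}
\Phi_{s_i}\big(O_i\times B(\Theta_i,2\rho)\big)\subset\Omega.
\end{equation}
Partition $\cK$ into finitely many cells, so small that the product of any two cells lies in some $O_i$. Fix a real trigonometric polynomial $\varphi$ on $\TT$ with $\int\varphi>0$ and $\varphi\le0$ outside $B(0,\rho)$. In the rest of the proof, implied constants depend only on these choices.

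\textbf{Step 2. Two large sets of candidates.} Let $a,b,I,J,T$ be given. By Lemma \ref{divide}, we may replace $I$ and $J$ by $\{1,a\}$-good subintervals so that
$$R^{-1}|J|<a|I|\le|J|\le \exp\big(-2T-2\max_i s_i\big).$$
Define $\ell\in\ZZ$ and $W,t>0$ by
$$a^3\le R^\ell<Ra^3,\qquad W^2=R^{\ell+1},\qquad W^2e^{-2t}=|J|.$$
Then $1\le W\le\min\{e^t,Ra^{3/2}\}$, and $t-s_i\ge T$ for all $i$.

The interval $J$ contains at least $96^\ell\ge R^{0.99\ell}\ge a^{2.97}$ non-overlapping $\{1,a\}$-good intervals of length $R^{-\ell}|J|$. List them from left to right, and choose a $\{1,a\}$-limit point in the first, the third, and so on. Let $S_1$ be the set of chosen points. Do the same in $I$, and let $S_2$ be the image of the resulting set under $\alpha\mapsto a\alpha+b$. Both $S_1$ and $S_2$ lie in $\cB$ and satisfy the spacing hypothesis of Lemma \ref{pairs}.

After passing to subsets, we may assume that $h_t$ maps each $S_j$ into a single cell, and still $\#S_j\gg a^{2.97}$. Choose $i$ with $h_t(S_1)\times h_t(S_2)\subset O_i$.

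\textbf{Step 3. Equidistribution of the torsion points.} Let $f_1$ and $f_2$ be the probability distributions on $(\ZZ/a\ZZ)^2$ of $v(\beta)$ and $w(\gamma)^{\mathsf T}$, where $\beta\in S_1$ and $\gamma\in S_2$ are chosen uniformly. The maps $M\mapsto M\left(\begin{smallmatrix}1\\0\end{smallmatrix}\right)$ and $M\mapsto-(1,b)M^{-1}$ on $\SL_2(\ZZ/a\ZZ)$ have fibers of size at most $a$. So the Cauchy--Schwarz inequality and Lemma \ref{pairs} give
\begin{equation}\label{l2}
\|f_j\|_2^2:=\sum_vf_j(v)^2\ll\frac{a\cdot a^{3.03}}{(\#S_j)^2}\ll a^{-1.9}\qquad(j=1,2).
\end{equation}
Let $Q$ be a nonzero integer $2\times2$ matrix. Its kernel in $(\ZZ/a\ZZ)^2$ has at most $a\|Q\|$ elements, as one sees from a row that contains a nonzero entry. With $e(x)=e^{2\pi\sqrt{-1}\,x}$, Parseval's identity yields
$$\sum_v\Big|\sum_zf_2(z)\,e\Big(\frac{v^{\mathsf T}Qz}{a}\Big)\Big|^2=a^2\sum_y\Big(\sum_{z:\,Qz=y}f_2(z)\Big)^2\le a^3\|Q\|\,\|f_2\|_2^2,$$
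where $v,y,z$ run over $(\ZZ/a\ZZ)^2$. By Cauchy--Schwarz and \eqref{l2},
$$\Big|\sum_{v,z}f_1(v)f_2(z)\,e\Big(\frac{v^{\mathsf T}Qz}{a}\Big)\Big|\le a^{3/2}\|Q\|^{1/2}\|f_1\|_2\|f_2\|_2\ll\|Q\|^{1/2}a^{-0.4}.$$
The sums on the left are the nontrivial Fourier coefficients of the distribution of $a^{-1}v(\beta)w(\gamma)$ in $\TT$. Consequently,
$$\frac1{\#S_1\,\#S_2}\sum_{\beta\in S_1}\sum_{\gamma\in S_2}\varphi\big(a^{-1}v(\beta)w(\gamma)-\Theta_i\big)=\int\varphi+O(a^{-0.4}).$$

\textbf{Step 4. Conclusion.} Take $a(\Omega)$ so large that for $a\ge a(\Omega)$ the last expression is positive and the error term in Lemma \ref{class} has norm less than $\rho$. Then there are $\beta_*\in S_1$ and $\gamma_*=a\alpha_*+b\in S_2$ for which the matrix $\Theta$ of that lemma lies in $B(\Theta_i,2\rho)$. By \eqref{cover},
$$d(t+s_i,t-s_i)\Lambda(\alpha_*,\beta_*,\gamma_*)\in\Omega.$$
This remains true on a neighborhood of $(\alpha_*,\beta_*,\gamma_*)$. As $\alpha_*$ and $\beta_*$ are $\{1,a\}$-limit points, they lie in arbitrarily short $\{1,a\}$-good subintervals of $I$ and $J$. Taking these for $I'$ and $J'$ completes the proof. \qed

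\section{Proof of Theorem \ref{main4}}\label{sec-proof}

Choose nonempty open sets $\Omega_1,\Omega_2,\ldots$ in $X_4$ such that each member of some countable base of the topology occurs as $\Omega_k$ for infinitely many odd $k$. We use the notation
$$(\xi_k,\xi_k')=(\gamma,\beta)\ \text{ for odd }k,\qquad(\xi_k,\xi_k')=(\beta,\gamma)\ \text{ for even }k.$$
We shall construct integers $a_k\ge\max\{3,a(\Omega_k)\}$ and $b_k$, and $\{1,a_k\}$-good intervals $I_k$ and $J_k$, so that the boxes
$$\Pi_k:=\{(\alpha,\beta,\gamma):\alpha\in I_k,\ \xi_k\in a_kI_k+b_k,\ \xi_k'\in J_k\}$$
are nested. Start with $a_1=\max\{3,a(\Omega_1)\}$, $b_1=0$ and $I_1=J_1=[0,1]$. The passage from $k$ to $k+1$ has three steps.

\textbf{Step 1.} If $k$ is odd, Proposition \ref{visit} gives $\{1,a_k\}$-good intervals $I'\subset I_k$, $J'\subset J_k$ and numbers $t_1^{(k)},t_2^{(k)}\ge k$ such that
\begin{equation}\label{hit}
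d\big(t_1^{(k)},t_2^{(k)}\big)\Lambda(\alpha,\beta,\gamma)\in\Omega_k\quad\text{for all }(\alpha,\beta,\gamma)\in I'\times J'\times(a_kI'+b_k).
\end{equation}
If $k$ is even, let $I'=I_k$ and $J'=J_k$.

\textbf{Step 2.} By Lemma \ref{tie}, there are integers $a_{k+1}\ge\max\{3,a(\Omega_{k+1})\}$ and $b_{k+1}$ and an $\cN_k$-good interval $I''\subset I'$ with $a_{k+1}I''+b_{k+1}\subset J'$, where
$$\cN_k:=\{1,\ a_k,\ a_{k+1},\ a_ka_{k+1}\}.$$

\textbf{Step 3.} Put $T_k=k\log a_{k+1}$. By Lemma \ref{divide}, there is an $\cN_k$-good interval $I_{k+1}\subset I''$ with
\begin{equation}\label{short}
a_ka_{k+1}|I_{k+1}|\le\theta e^{-2T_k}.
\end{equation}
Set $J_{k+1}=a_kI_{k+1}+b_k$.

\medskip
Since $I_{k+1}$ is $\cN_k$-good, both $I_{k+1}$ and $J_{k+1}$ are $\{1,a_{k+1}\}$-good. As $(\xi_{k+1},\xi_{k+1}')=(\xi_k',\xi_k)$, every point of $\Pi_{k+1}$ satisfies
\begin{equation}\label{nested}
\begin{gathered}
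\alpha\in I_{k+1}\subset I',\qquad \xi_k\in a_kI_{k+1}+b_k\subset a_kI'+b_k,\\
\xi_k'\in a_{k+1}I_{k+1}+b_{k+1}\subset J'.
\end{gathered}
\end{equation}
In particular $\Pi_{k+1}\subset\Pi_k$, and the induction is complete.

By \eqref{short}, the boxes shrink to a single point $(\alpha,\beta,\gamma)$. Property (2) of the theorem follows from \eqref{hit}, \eqref{nested} and the choice of the sets $\Omega_k$.

We now prove (1). All three sides of each box are good intervals, so $\alpha,\beta,\gamma\in\cB$. For $r\le1/2$, the assertion is therefore Lemma \ref{criterion}(1). For $r>1/2$, we first check that \eqref{relation} holds with $(\xi,\xi',a,b,T)=(\xi_k,\xi_k',a_k,b_k,T_k)$, for every $k$. By \eqref{short} and \eqref{nested},
$$|\xi_k-a_k\alpha-b_k|\le a_k|I_{k+1}|\le e^{-2T_k}.$$
Also, $a_k\xi_k'$ lies in an integer translate of the good interval $a_ka_{k+1}I_{k+1}$, whose length is at most $\theta e^{-2T_k}$. Hence $q\langle qa_k\xi_k'\rangle>c$ for $1\le q\le e^{T_k}$, as required. Lemma \ref{criterion}(2) now gives
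\begin{equation}\label{range}
\delta\big(d(rt,(1-r)t)\Lambda_0\big)>\epsilon\qquad\text{whenever }\ \frac{\log a_k}{2r-1}\le t\le T_k.
\end{equation}
Fix an integer $k_0\ge1/(2r-1)$, and let $t>T_{k_0}$. Since $T_k\to\infty$, there is a least $k>k_0$ with $t\le T_k$. Then
$$t>T_{k-1}=(k-1)\log a_k\ge\frac{\log a_k}{2r-1},$$
so \eqref{range} applies. This proves Theorem \ref{main4}. \qed

\section{Proof of main theorems}

\subsection{Consequences of Theorem \ref{main4}}
Theorem \ref{main2} follows at once, with $Y=Y(\alpha,\beta,\gamma)$.

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\Lambda_0$ be as in Theorem \ref{main4}, and put
$$\Lambda=\omega\Lambda_0,\qquad \omega=\begin{pmatrix}I_2&0\\I_2&I_2\end{pmatrix}.$$
As $t_1,t_2\to+\infty$, we have $d(t_1,t_2)\,\omega\,d(t_1,t_2)^{-1}\to I_4$. So $D\Lambda$ is dense by Theorem \ref{main4}(2).

In the notation of \eqref{forms}, the vectors of $\Lambda$ are $(L_1,L_2,L_1+q_1,L_2+q_2)$. Given $(t_1,t_2)\in\RR^2$, let $L_i'=L_i$ if $t_i\ge0$, and $L_i'=L_i+q_i$ if $t_i<0$. In both cases
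$$\max\big\{e^{|t_i|}|L_i'|,\ e^{-|t_i|}|q_i|\big\}\le2\max\big\{e^{t_i}|L_i|,\ e^{-t_i}|L_i+q_i|\big\}.$$
Passing from $L_i$ to $L_i+q_i$ amounts to replacing $p_i$ by $p_i+q_i$. So if we started from a nonzero vector of $\Lambda$, then $(L_1',L_2',q_1,q_2)$ is a nonzero vector of $\Lambda_0$. It follows that
$$\delta\big(d(t_1,t_2)\Lambda\big)\ge\tfrac12\,\delta\big(d(|t_1|,|t_2|)\Lambda_0\big).$$
By Theorem \ref{main4}(1), the first assertion holds with $K=\{\delta\ge\epsilon/2\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $n\ge5$, and let $\Lambda$ be as in Theorem \ref{main1}. The ring of integers of a totally real field of degree $n-4$ gives a lattice $\Lambda'\in X_{n-4}$ whose $A_{n-4}$-orbit is bounded. Consider the group $D\times A_{n-4}$, of dimension $n-3$, and the lattice $\Lambda\oplus\Lambda'$. The value of $\delta$ on a direct sum is the smaller of its values on the summands. So every one-parameter subgroup has a bounded orbit, and the whole group does not.
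\end{proof}

\subsection{Proof of Theorem \ref{main3}}
Each set $\Bad(\br^i,\bs^i)$ has Hausdorff dimension $m_in_i$; see \cite{KW} or \cite{Wu1}. This remains true after countably many hypersurfaces are removed. Fix $Y_i\in\Bad(\br^i,\bs^i)$ for $1\le i\le k$, where $Y_1$ has algebraically independent entries. Let $\cA$ be the affine space of real $m\times n$ matrices with upper left block $Y_1$. Projections do not increase dimension, so it suffices to find one matrix of the required kind in $\cA$.

Let $\Delta$ be the block diagonal matrix with blocks $Y_1,\ldots,Y_k$. Let $\fn^+$ and $\fn^-$ be the spaces of strictly block upper and strictly block lower triangular real $m\times n$ matrices. By a \emph{state} we mean a triple $(Y,L,U)$ in which $Y\in\cA$, the matrix $L\in\GL_m(\ZZ)$ is block lower triangular, the matrix $U\in\GL_n(\ZZ)$ is block upper triangular, the diagonal blocks of $L$ and $U$ are identity matrices, and
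$$Y\equiv L\Delta U.$$
Here and below, congruences are taken modulo integer matrices.

\begin{lemma}\label{state}
There is $\epsilon_0>0$ with the following property. For each separated $\lambda$ there is $\sigma>0$ such that every state $(Y,L,U)$ satisfies
$$\delta\big(g_t^{\br(\lambda),\bs(\lambda)}u_Y\ZZ^{m+n}\big)\ge\epsilon_0/2\qquad\text{whenever }e^{\sigma t}\ge\min\{\|L^{-1}\|,\|U\|\}.$$
\end{lemma}

\begin{proof}
Let $\epsilon_0>0$ be a lower bound for $\delta$ on the $k$ forward trajectories of $Y_1,\ldots,Y_k$. Abbreviate $f_t=g_t^{\br(\lambda),\bs(\lambda)}$. We first note that
\begin{equation}\label{triangular}
\delta(f_tu_Z\ZZ^{m+n})\ge\epsilon_0\qquad\text{for all }Z\in\Delta+\fn^\pm\text{ and }t\ge0.
\end{equation}
Indeed, split a nonzero integer vector $(\bp,\bq)$ into blocks $(\bp_i,\bq_i)$. If $Z\in\Delta+\fn^+$, take the largest $i$ with $(\bp_i,\bq_i)\ne0$; if $Z\in\Delta+\fn^-$, take the smallest. The $i$-th block of $Z\bq+\bp$ is then $Y_i\bq_i+\bp_i$. So \eqref{triangular} follows from the bound for $Y_i$ at time $\lambda_it$.

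Let $\sigma>0$ be the least difference between a coordinate in one block and a coordinate in a later block, in $\br(\lambda)$ or in $\bs(\lambda)$. We have
$$u_Y\ZZ^{m+n}=\diag(L,I_n)\,u_{\Delta U}\ZZ^{m+n}=\diag(I_m,U^{-1})\,u_{L\Delta}\ZZ^{m+n},$$
with $\Delta U\in\Delta+\fn^+$ and $L\Delta\in\Delta+\fn^-$. For $t\ge0$,
$$\|f_t\,\diag(L^{-1},I_n)f_{-t}\|\le1+e^{-\sigma t}\|L^{-1}\|,\qquad\|f_t\,\diag(I_m,U)f_{-t}\|\le1+e^{-\sigma t}\|U\|.$$
Under our hypothesis one of these norms is at most $2$, and \eqref{triangular} gives the result.
\end{proof}

We pass from one state to another by two kinds of \emph{moves}:
\begin{align*}
(Y,L,U)&\longmapsto(Y+LE,\ L,\ U+Q),&&E\in\fn^+,\quad E\equiv\Delta Q,\\
(Y,L,U)&\longmapsto(Y+EU,\ L+Q,\ U),&&E\in\fn^-,\quad E\equiv Q\Delta.
\end{align*}
In the first, $Q$ is a strictly block upper triangular integer $n\times n$ matrix. In the second, it is a strictly block lower triangular integer $m\times m$ matrix.

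The matrices $E$ that occur are dense in $\fn^+$ and $\fn^-$ respectively. By Kronecker's theorem, this holds provided that neither $Y_i\bq$ nor $Y_i^{\mathsf T}\bp$ is integral for nonzero integer vectors $\bq,\bp$. Such a relation would give a vector tending to zero in the lattices on the trajectory of $Y_i$, or in their duals. This is impossible for a bounded trajectory.

A \emph{chain} is a finite or infinite sequence of states $(Y^{(j)},L_j,U_j)$, $j\ge0$, that starts at $(\Delta,I_m,I_n)$ and proceeds by moves, together with closed balls $B_j\subset\cA$. We require that $B_j$ be centered at $Y^{(j)}$, be contained in $B_{j-1}$ for $j\ge1$, and have positive radius at most $H_j^{-2j}$, where
$$H_j:=3\max\{\|L_j^{-1}\|,\|U_j\|\}.$$
A finite chain can be prolonged by any move with sufficiently small $E$.

\begin{lemma}\label{escape}
Let $p$ be a nonzero polynomial function on $\cA$. Every finite chain can be prolonged to a finite chain at whose last matrix $p$ does not vanish.
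\end{lemma}

\begin{proof}
Let $\cR\subset\cA$ be the set of last matrices of all finite prolongations of the given chain. We show that if a polynomial $p$ vanishes on $\cR$, then so do all its first partial derivatives. By iteration all derivatives of $p$ then vanish at a point, so $p=0$.

Let $(Y,L,U)$ be the last state of a prolongation. We have $p(Y+LE)=0$ for a dense set of $E$ near $0$ in $\fn^+$, and likewise for the second kind of move. Therefore
\begin{equation}\label{tangent}
dp_Y(L\fn^+)=0,\qquad dp_Y(\fn^-U)=0.
\end{equation}
Write $E_{ij}$ for a matrix unit of the appropriate size. Let $i>m_1$ and $j>n_1$. By Dirichlet's theorem, there are integers $N_\nu\to\infty$ such that $N_\nu E_{i1}\Delta$ tends to zero modulo integer matrices. So for large $\nu$ we can prolong the chain by one more move, to a state $(Y_\nu',L+N_\nu E_{i1},U)$ with $Y_\nu'\to Y$. Applying \eqref{tangent} at that state gives
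$$dp_{Y_\nu'}\big((L+N_\nu E_{i1})E_{1j}\big)=0.$$
Divide by $N_\nu$ and pass to the limit. We obtain $dp_Y(E_{ij})=0$. These matrices $E_{ij}$, together with $L\fn^+$ and $\fn^-U$, span all matrices whose upper left block is zero. Hence $dp_Y=0$.
\end{proof}

Now enumerate the nonzero polynomials with integer coefficients in the $mn$ matrix entries. None of them vanishes identically on $\cA$, since the entries of $Y_1$ are algebraically independent. Treat them one at a time: prolong the current chain by one move, prolong it further by Lemma \ref{escape}, and then shrink the last ball until the polynomial has no zero on it. This produces an infinite chain. Its balls shrink to a matrix $Y\in\cA$ with algebraically independent entries.

Finally, let $\lambda$ be separated, and let $\sigma$ and $f_t$ be as in Lemma \ref{state} and its proof. Suppose that $j\ge1$ and
\begin{equation}\label{window}
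\sigma^{-1}\log H_{j-1}\le t\le j\log H_j.
\end{equation}
Each move keeps one of $L$ and $U$ fixed, so $\min\{\|L_j^{-1}\|,\|U_j\|\}\le H_{j-1}$. Thus Lemma \ref{state} applies to the $j$-th state at time $t$. Moreover,
$$\|f_tu_{Y^{(j)}-Y}f_{-t}\|\le1+e^{2t}H_j^{-2j}\le2.$$
It follows that $\delta(f_tu_Y\ZZ^{m+n})\ge\epsilon_0/4$. The right endpoints in \eqref{window} tend to infinity. For $j\ge1/\sigma$, the left endpoint for $j+1$ does not exceed the right endpoint for $j$. So every sufficiently large $t$ satisfies \eqref{window} for some $j$, and $Y\in\Bad(\br(\lambda),\bs(\lambda))$. This completes the proof of Theorem \ref{main3}. \qed

\begin{thebibliography}{99}

\bibitem{An} J. An, \emph{2-dimensional badly approximable vectors and Schmidt's game}, Duke Math. J. \textbf{165} (2016), 267--284.

\bibitem{AGK} J. An, L. Guan and D. Kleinbock, \emph{Bounded orbits of diagonalizable flows on $\SL_3(\RR)/\SL_3(\ZZ)$}, Int. Math. Res. Not. IMRN (2015), 13623--13652.

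\bibitem{BPV} D. Badziahin, A. Pollington and S. Velani, \emph{On a problem in simultaneous Diophantine approximation: Schmidt's conjecture}, Ann. of Math. (2) \textbf{174} (2011), 1837--1883.

\bibitem{BNY} V. Beresnevich, E. Nesharim and L. Yang, \emph{$\Bad(\mathbf{w})$ is hyperplane absolute winning}, Geom. Funct. Anal. \textbf{31} (2021), 1--33.

\bibitem{CS} J. W. S. Cassels and H. P. F. Swinnerton-Dyer, \emph{On the product of three homogeneous linear forms and indefinite ternary quadratic forms}, Philos. Trans. Roy. Soc. London Ser. A \textbf{248} (1955), 73--96.

\bibitem{Da} S. G. Dani, \emph{Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. Reine Angew. Math. \textbf{359} (1985), 55--89.

\bibitem{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. (2) \textbf{164} (2006), 513--560.

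\bibitem{GW} L. Guan and W. Wu, \emph{Bounded orbits of certain diagonalizable flows on $\SL_n(\RR)/\SL_n(\ZZ)$}, arXiv:1605.08510.

\bibitem{GY} L. Guan and J. Yu, \emph{Weighted badly approximable vectors and games}, arXiv:1509.08050.

\bibitem{Kh} A. Khintchine, \emph{\"Uber eine Klasse linearer diophantischer Approximationen}, Rend. Circ. Mat. Palermo \textbf{50} (1926), 170--195.

\bibitem{Kl} D. Kleinbock, \emph{Flows on homogeneous spaces and Diophantine properties of matrices}, Duke Math. J. \textbf{95} (1998), 107--124.

\bibitem{KM} D. Kleinbock and G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2 \textbf{171} (1996), 141--172.

\bibitem{KW} D. Kleinbock and B. Weiss, \emph{Modified Schmidt games and Diophantine approximation with weights}, Adv. Math. \textbf{223} (2010), 1276--1298.

\bibitem{Mar} G. A. Margulis, \emph{Problems and conjectures in rigidity theory}, in: Mathematics: Frontiers and Perspectives, Amer. Math. Soc., Providence, RI, 2000, 161--174.

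\bibitem{Mau} F. Maucourant, \emph{A nonhomogeneous orbit closure of a diagonal subgroup}, Ann. of Math. (2) \textbf{171} (2010), 557--570.

\bibitem{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991), 207--227.

\bibitem{S1} W. M. Schmidt, \emph{On badly approximable numbers and certain games}, Trans. Amer. Math. Soc. \textbf{123} (1966), 178--199.

\bibitem{S2} W. M. Schmidt, \emph{Open problems in Diophantine approximation}, in: Diophantine Approximations and Transcendental Numbers (Luminy, 1982), Progr. Math. \textbf{31}, Birkh\"auser, Boston, 1983, 271--287.

\bibitem{Sh} U. Shapira, \emph{A solution to a problem of Cassels and Diophantine properties of cubic numbers}, Ann. of Math. (2) \textbf{173} (2011), 543--557.

\bibitem{WW} Z. W. Wang and Y. Wei, \emph{Inhomogeneous bounded orbits of diagonal groups}, arXiv:2612.46066.

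\bibitem{Wu1} C. Wu, \emph{$\Bad(\br;\bs)$ is hyperplane absolute winning}, arXiv:2609.22016.

\bibitem{Wu2} C. Wu, \emph{Bounded orbits on homogeneous spaces and bounded geodesics on locally symmetric spaces}, arXiv:2610.24979.

\end{thebibliography}

\end{document}
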